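\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Real opers, Stokes data, and irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study linear differential operators of any order on a compact Riemann surface, with singularities of prescribed and possibly irregular formal type. We prove that the operators with real monodromy and Stokes data form a discrete set, as the analytic Langlands correspondence leads one to expect, and that the same holds for pairs of operators with complex conjugate data. The method also gives an exponential lower bound for these data in terms of the accessory parameters.
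\end{abstract}

\maketitle

\section{Introduction}

A linear differential equation on a compact Riemann surface has two kinds of parameters. The accessory parameters are the coefficients that remain free once the formal behavior at the singular points is fixed. The monodromy and Stokes matrices describe how local solutions fit together. The first kind range over an affine space, the second over a character variety, and the map between them is transcendental. Our goal is to show that reality of the monodromy and Stokes matrices is a quantization condition on the accessory parameters, whatever the order of the equation and the nature of its singularities.

The question comes from the analytic Langlands correspondence of Teschner~\cite{Teschner} and Etingof, Frenkel, and Kazhdan~\cite{EFK1}. This correspondence predicts that opers with real monodromy label the spectrum of a family of compact Hecke operators, and so they ought to form a discrete set. Here we prove discreteness in the presence of arbitrary wild ramification.

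\subsection{Opers without singularities}

Let us first recall the situation on a closed surface of genus at least two. An oper for $\mathrm{SL}_2$ is essentially a projective structure, and Faltings~\cite{Faltings} proved that those with real monodromy are isolated. Baba~\cite{Baba} showed more generally that the projective structures on two distinct marked Riemann surfaces, of either orientation, have a discrete set of monodromies in common.

In higher rank, discreteness was conjectured in~\cite{EFK1}, Conjecture~1.11(1). It was recently proved for $\mathrm{SL}_n$ by Dimakis and Wentworth~\cite{DW}, who also report a forthcoming proof by Etingof, Frenkel, and Kazhdan. Dimakis and Wentworth show that opers meet the real locus transversally. They use the irreducibility of opers and the definiteness of a Hermitian form given by an integral over the surface. When there are singularities, an oper can be reducible and this integral need not converge.

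\subsection{Irregular singularities and Stokes data}

The correspondence with regular singularities was worked out for $\mathrm{PGL}_2$ on~$\mathbb{P}^1$ in~\cite{EFK2}, and a framework allowing wild ramification appears in~\cite{EFK3}, Section~2.14. Klyuev and Wang~\cite{KW} proved that the wild Hecke operators for $\mathrm{PGL}_2$ on~$\mathbb{P}^1$ are compact and that their eigenvalues solve equations with irregular singularities. They point out that the reality condition must then involve the Stokes data as well as the monodromy.

Let $X$ be a compact Riemann surface and $P\subset X$ a finite set. A monic differential operator of order~$n$ with poles in~$P$ has a formal type~$\tau$, which records the exponential factors and the exponents of its formal solutions at each pole. The operators of type~$\tau$ form a finite-dimensional affine space~$\Op(\tau)$. For example, the operators
\[
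\frac{d^n}{dx^n}-x^d+\sum_{(i+1)/d+(j+1)/n<1}b_{ij}\,x^i\frac{d^j}{dx^j}
\]
on~$\mathbb{P}^1$ have the same formal type for all values of the~$b_{ij}$.

We call two operators \emph{conjugate} if there is an antilinear isomorphism between their local systems of solutions which has moderate growth at the poles. This amounts to an isomorphism between the monodromy and Stokes data of one operator and the complex conjugate data of the other (see Section~\ref{sec:stokes} and~\cite{Sabbah}). An operator is \emph{real} if it is conjugate to itself. In particular, it is real if its monodromy and Stokes matrices can all be chosen real.

\begin{theorem}
\label{thm:real}
For every $X$, $P$, $n$, and formal type~$\tau$, the real operators form a closed discrete subset of~$\Op(\tau)$.
\end{theorem}

There is no genericity assumption. The exponential factors may be ramified or repeated, they may agree to any order, the exponents may be resonant, and the operators may be reducible. We deduce the theorem from an analog of Baba's theorem for a surface and its mirror image.

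\begin{theorem}
\label{thm:pairs}
Let $\tau$ and $\wt\tau$ be formal types with the same exponential factors. Then the conjugate pairs form a closed discrete subset of $\Op(\tau)\times\Op(\wt\tau)$.
\end{theorem}

In Section~\ref{sec:groups} we prove a similar statement for every simple adjoint group, assuming that each singularity is regular or has regular semisimple leading term. We do not prove transversality, and we do not address the existence of real opers or their relation to Hecke eigenfunctions.

\subsection{Growth of the Stokes data}

On a closed surface, the monodromy map on opers is proper. This was shown in~\cite{GKM} for $n=2$ and in~\cite{Wentworth} for all~$n$. To state a version with irregular singularities, fix a finite cover of $X\setminus P$ by disks and sectors. A \emph{Stokes cocycle} is the collection $g$ of transition matrices between bases of solutions on these sets, where the bases on the sectors are adapted to the exponential factors (Definition~\ref{def:adapted}). We write $\|g\|$ for the supremum of the norms of these matrices.

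\begin{theorem}
\label{thm:growth}
Fix $L_0\in\Op(\tau)$ and a norm on the vector space underlying~$\Op(\tau)$. There is a constant $C>0$ such that every Stokes cocycle $g$ of every $L\in\Op(\tau)$ on the given cover satisfies
\[
\log\|g\|\geq C^{-1}|L-L_0|^{1/n}-C.
\]
\end{theorem}

Thus the Stokes data of a divergent sequence in $\Op(\tau)$ leave every compact set, however the bases are chosen.

\subsection{Spectral curves}

The proofs rest on the principle that large conjugate operators have nearly the same spectral curve. The conjugate pairs then lie in a complex analytic set which stays close to a totally real subspace at infinity, and such a set has dimension zero.

To compare two spectral curves, we study the singular values of the isomorphism between the local systems. The model for this step is the subharmonicity of the distance between harmonic maps, which is related to WKB asymptotics by the work of Katzarkov, Noll, Pandit, and Simpson~\cite{KNPS} and Mochizuki~\cite{Mochizuki}. We argue directly with the differential equations.

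The difficulty caused by an irregular singularity is that turning points run into it as the accessory parameters grow, at several different rates. A limit taken on compact subsets of $X\setminus P$ can therefore lose all of the information. We must instead work on a chain of cylinders near each pole. These cylinders are joined by necks of unbounded length, and the exponents of the equation on them have different orders of magnitude. The norms of Section~\ref{sec:operators} and the maximum principle of Section~\ref{sec:comparison} treat all of these scales at once.

\section{Differential operators}
\label{sec:operators}

In this section, we describe the space of operators of a given formal type and equip it with a family of norms.

\subsection{Formal types}

Let $X$ be a compact connected Riemann surface, let $P\subset X$ be finite and nonempty, and put $X^\circ=X\setminus P$. An \emph{operator} will mean a differential operator $L:\mathcal{O}\to\omega^{\otimes n}$ of order~$n$ and principal symbol~$1$ which is holomorphic on~$X^\circ$ and meromorphic on~$X$. Operators on another line bundle take this form after we choose a meromorphic section and add its divisor to~$P$. The solutions of~$L$ form a local system $\V(L)$ on~$X^\circ$.

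At each $p\in P$ choose a coordinate~$z$, defined near a closed disk $|z|\leq1$, so that these disks are disjoint. We write
\[
w=-\log z,\qquad t=\Re w,\qquad \partial=d/dw,
\]
and call the region $t\geq0$ the \emph{end} at~$p$. Fractional powers of~$z$ are regarded as functions of~$w$. Let $\Q$ be the span of the functions $z^{-r}=e^{rw}$ for rational $r>0$. The degree of $c\in\Q$ is the largest $r$ that occurs in~$c$, with $\deg0=0$. We put
\[
L^c=e^{-\int c}\,L\,e^{\int c}=\sum_jL^c_j\,\partial^j.
\]

\begin{theorem}[\cite{vdPS}, Section~3.1]
At each $p\in P$ there is a factorization $L=(\partial-\mu_1)\cdots(\partial-\mu_n)$ in which the $\mu_i$ are formal Laurent series in a root of~$z$.
\end{theorem}

Let $\lambda_i\in\Q$ be the polar part of~$\mu_i$. For $s\geq0$, give the monomial $z^m\partial^j$ the \emph{$s$-weight} $sj-m$. Commuting $\partial$ past a function produces a term whose weight is lower by~$s$. Since $L^c=\prod_i(\partial+c-\mu_i)$, the top $s$-weight of~$L^c$ is
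\[
D_c(s)=\sum_i\max\bigl(s,\deg(c-\lambda_i)\bigr).
\]
For $s>0$, the part of top weight depends only on the~$\lambda_i$. For $s=0$, it has the form $\alpha z^{-D_c(0)}I_c(\partial)$. Here $\alpha\neq0$ depends only on the~$\lambda_i$, and $I_c$ is a monic polynomial whose degree is the number of indices with $\lambda_i=c$.

\begin{definition}
The \emph{formal type} of~$L$ is the collection of polynomials~$I_c$ for all $p\in P$ and $c\in\Q$. We call the $\lambda_i$ the \emph{polar parts} at~$p$. If $q_i\in\Q$ is the primitive of~$\lambda_i$, then the $e^{q_i}$ are the \emph{exponential factors}.
\end{definition}

Let $B$ be the space of differential operators $\delta:\mathcal{O}\to\omega^{\otimes n}$ of order $<n$, with poles in~$P$, such that $\delta^c$ has $0$-weight less than $D_c(0)$ for each $p$ and each polar part~$c$ at~$p$. This condition bounds the pole orders, so $B$ is finite-dimensional. It depends only on the polar parts.

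\begin{lemma}
If $L_0$ has formal type~$\tau$, then $\Op(\tau)=L_0+B$.
\end{lemma}

\begin{proof}
If $L$ has type~$\tau$, then $L^c$ and $L_0^c$ have the same part of top $0$-weight, so $L-L_0\in B$. Conversely, if $L-L_0\in B$, then the two operators have the same $I_c$ for each polar part $c$ of~$L_0$. The degrees of these polynomials add up to~$n$, so $L$ has no other polar parts.
\end{proof}

\subsection{A family of norms}

For $R\geq1$, $t\geq0$, and a polar part~$c$, put
\[
\Pi_c(R,t)=\prod_i\max\bigl(R,e^{t\deg(c-\lambda_i)}\bigr).
\]
If $\delta$ has order $<n$, we define
\[
\|\delta\|_R=\max_{p,c,j}\ \sup_{t\geq0}\ \frac{|\delta^c_j(w)|\,R^j}{\Pi_c(R,t)},
\]
where $c$ runs over the polar parts at~$p$.

\begin{lemma}
\label{lem:norms}
Let $L$ and $\wt L$ be operators with the given polar parts.
\begin{enumerate}
\item We have $|L^c_j|R^j\leq C\,\Pi_c(R,t)$ on each end, with $C$ independent of~$R$.
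\item The number $\|L-\wt L\|_R$ is finite, is continuous in~$R$, and tends to zero as $R\to\infty$.
\item If $\delta\in B$ and $\|\delta\|_R\leq1$, then on a compact subset of any chart of~$X^\circ$, the coefficient of the $j$th derivative in~$\delta$ is $O(R^{n-j})$, uniformly in $\delta$ and~$R$. In particular, $|\delta|=O(R^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomials $z^m\partial^j$ with $m>0$ add up to an operator with bounded coefficients, and $R^j/\Pi_c\leq R^{j-n}$. For each of the finitely many other monomials, $\log(e^{-mt}R^j/\Pi_c)$ is a homogeneous piecewise linear function of $(t,\log R)$ on the closed quadrant. Its value at $(1,s)$ is $sj-m-D_c(s)$. For a monomial of~$L^c$ this function is nonpositive, which proves~(1). For a monomial of $(L-\wt L)^c$ it is negative whenever $\log R>0$, and hence it is at most $-\eta\log R$ for some $\eta>0$. Replacing $R$ by $R'\geq R$ changes $R^j/\Pi_c$ by a factor between $(R'/R)^{-n}$ and $(R'/R)^n$. This proves~(2).

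For~(3), write $B=\bigoplus_jB_j$ where the nonzero elements of~$B_j$ have order exactly~$j$. On the circle $t=0$ we have $|\delta^c_j|\leq R^{n-j}$. The supremum of the leading coefficient on this circle is a norm on~$B_j$. By descending induction on~$j$, the component of~$\delta$ in~$B_j$ is $O(R^{n-j})$.
\end{proof}

\subsection{Frames from exponentials}

Given holomorphic functions $\gamma_1,\dots,\gamma_n$ of~$w$, put
\[
e_i=e^{\int\gamma_i},\qquad L[\gamma_i]=e_i^{-1}Le_i,\qquad \Delta_i=\prod_{l\neq i}(\gamma_i-\gamma_l).
\]
Let $W$ be the matrix with entries $W_{ji}=e_i^{-1}\partial^{j-1}e_i$, and let $(\kappa_i)$ be the last column of~$W^{-1}$.

\begin{lemma}
\label{lem:frame}
Suppose the $\gamma_i$ vary in a sequence. Assume that, locally uniformly, each difference $\gamma_i-\gamma_l$ with $i\neq l$ either tends to a nonzero constant or tends to infinity with bounded logarithmic derivative. Then
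\[
\det W\sim\prod_{i<l}(\gamma_l-\gamma_i),\qquad \kappa_i\sim1/\Delta_i,\qquad \kappa_i'/\kappa_i=O(1)
\]
locally uniformly. The substitution $(\partial^{j-1}s)_j=W\diag(\kappa_i)\,v$ turns $Ls=0$ into
\begin{equation}
\label{eqn:system}
v_i'=(\gamma_i-\kappa_i'/\kappa_i)\,v_i-\sum_l\kappa_lL[\gamma_l]\,v_l.
\end{equation}
\end{lemma}

\begin{proof}
The Wronskian of $e_1,\dots,e_n$ is $e_1$ times the Wronskian of the functions $(\gamma_l-\gamma_1)e_l$ for $l\geq2$. Passing to these functions adds to $\gamma_l-\gamma_i$ the logarithmic derivative of $(\gamma_l-\gamma_1)/(\gamma_i-\gamma_1)$. This correction is bounded, and it tends to zero if $\gamma_l-\gamma_i$ is bounded. By Cauchy's estimates the new family satisfies the same hypothesis, and the formula for $\det W$ follows by induction. Cramer's rule then gives the statements about~$\kappa_i$.

Put $x_i=\kappa_iv_i$. Differentiating the substitution shows that $\sum_iW_{ji}(x_i'-\gamma_ix_i)$ vanishes for $j<n$ and equals $-\sum_lL[\gamma_l]x_l$ for $j=n$. This is equivalent to~\eqref{eqn:system}.
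\end{proof}

\section{Stokes data}
\label{sec:stokes}

In this section, we construct solutions on sectors and show that the closure of the set of conjugate pairs is analytic. The constructions are classical (see~\cite{Wasow}), but we give proofs because we need them to be uniform.

\subsection{Splitting a system}

Let $\Omega\subset\C$ be a closed convex set with nonempty interior. Functions on~$\Omega$ are assumed continuous, and holomorphic in the interior. Let $D$ be a block diagonal matrix whose blocks are scalar functions~$d_a$. We say $D$ is \emph{$\sigma$-separated} if for each $a\neq b$ there is a point $x_{ab}\in\Omega\cup\{\infty\}$ with the following property: every $w\in\Omega$ is joined to~$x_{ab}$ by a path in~$\Omega$ along which $\Re\int(d_a-d_b)$ increases at rate at least~$\sigma$ per unit length. If $x_{ab}=\infty$, we require that any two of these paths eventually coincide.

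\begin{lemma}
\label{lem:split}
Suppose $D$ is $\sigma$-separated and $\epsilon=\sup\|E\|/\sigma$ is sufficiently small in terms of~$n$. Then there is a matrix $Q=O(\epsilon)$, depending holomorphically on~$E$, such that the substitution $v=(1+Q)\hat v$ turns $v'=(D+E)v$ into
\[
\hat v'=\bigl(D+(E+EQ)^{\mathrm{d}}\bigr)\hat v.
\]
Here the superscript denotes the block diagonal part.
\end{lemma}

\begin{proof}
We need a block off-diagonal solution of $Q'=[D,Q]+F(Q)$, where
\[
F(Q)=E+EQ-(1+Q)(E+EQ)^{\mathrm{d}}.
\]
It suffices to solve
\[
Q_{ab}(w)=-\int_w^{x_{ab}}\exp\Bigl(-\int_w^\xi(d_a-d_b)\Bigr)F(Q)_{ab}(\xi)\,d\xi.
\]
The integral operator has norm at most $1/\sigma$ on bounded functions, so the contraction mapping principle applies.
\end{proof}

We will often use the following local form. Suppose that, along a sequence, each difference is $d_a-d_b=\sigma_{ab}(f_{ab}+o(1))$ near a point~$x$, with constants $\sigma_{ab}>0$ and $f_{ab}(x)\neq0$. Choose a direction~$\theta$ with $\Re(e^{i\theta}f_{ab}(x))\neq0$ for all $a\neq b$. Let $\Omega$ be a small thin rhombus centered at~$x$ with long diagonal in this direction. Using straight segments to the two tips, we see that $D$ is $\sigma$-separated with $\sigma$ comparable to $\min\sigma_{ab}$. If $E=o(\min\sigma_{ab})$, the lemma therefore applies with $Q=o(1)$.

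\subsection{Adapted bases}

Consider a holomorphic family of meromorphic connections on a fixed bundle, with poles in~$P$, parametrized by a vector space~$B$. We call it \emph{prepared} if near each pole there is a frame, meromorphic in a root $\zeta$ of~$z$ and independent of~$\delta\in B$, in which the flat sections satisfy
\begin{equation}
\label{eqn:prepared}
v'=\bigl(\diag(\lambda_i)+E(\zeta,\delta)\bigr)v,
\end{equation}
where $\lambda_i\in\Q$, the matrix $E$ is holomorphic at $\zeta=0$, and $E(0,\delta)$ is independent of~$\delta$.

The family $\Op(\tau)$ is prepared. To see this, take for the $\gamma_i$ the functions $c+m$, where $c$ is a polar part and $m=1,\dots,\deg I_c$. Lemma~\ref{lem:frame} applies to their translates as $t\to\infty$. It shows that $\kappa_l$ has exact order $z^{D_c(0)}$ when $\gamma_l=c+m$. Hence $\kappa_lL[\gamma_l]$ has a finite limit, determined by~$I_c(m)$, and \eqref{eqn:system} has the required form.

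A \emph{sector} is a region $\{t>T,\ |\Im w-\theta|<\eta\}$ in an end, with $\eta<\pi$. A function on it is \emph{moderate} if it is $O(e^{Kt})$ for some~$K$. Looking at the leading term of $q\in\Q$, we see that if $e^q$ is moderate on a sector, then it is bounded on every sector whose closed interval of directions lies inside the given one. We call such a sector \emph{narrower}.

\begin{definition}
\label{def:adapted}
A basis of solutions on a sector is \emph{adapted} if its fundamental matrix in a meromorphic frame is $M\diag(e^{q_i})$ with $M$ and $M^{-1}$ moderate.
\end{definition}

\begin{proposition}
\label{prop:adapted}
For a prepared family there is a constant $K$ with the following property. Each direction at each pole lies in a sector on which there is an adapted basis, holomorphic in $\delta$ near any given point of~$B$, with $M^{\pm1}=O(e^{Kt})$.
\end{proposition}

\begin{proof}
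Let $\theta$ be the direction, and consider the pointed strip
\[
\Omega=\{|\Im w-\theta|\leq\eta,\ \ t\geq T+|\Im w-\theta|/\eta\},
\]
where we first take $\eta$ small and then $T$ large. A nonzero difference of polar parts is asymptotic to $\alpha e^{r(w-i\theta)}$ with $r>0$ and $\alpha\neq0$. If $\Re\alpha<0$, join $w$ to the tip by a segment. If $\Re\alpha>0$, move to the right with slope $\pm\eta$ as far as the central line, and follow this line to infinity. If $i\alpha$ is real and positive, move vertically to the upper boundary and follow it to infinity. If $i\alpha$ is real and negative, use the lower boundary. These paths show that $\diag(\lambda_i)$ is $\sigma$-separated, with $\sigma\to\infty$ as $T\to\infty$.

By Lemma~\ref{lem:split}, we may thus replace $E$ in~\eqref{eqn:prepared} by a matrix which commutes with $\diag(\lambda_i)$ and is bounded in terms of $E(0,\delta)$. The result follows from Gronwall's inequality.
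\end{proof}

If $g$ is the transition matrix between two adapted bases, then $g_{li}=0$ unless $e^{q_l-q_i}$ is moderate. It follows that \emph{every} adapted basis satisfies $M^{\pm1}=O(e^{Kt})$ on narrower sectors, with the same~$K$.

\subsection{Conjugate pairs}

Now take two prepared families over~$B$ with the same polar parts. Let $H:\V_\delta\to\wt\V_{\wt\delta}$ be an antilinear isomorphism of local systems, with matrix $h$ in adapted bases on a sector. In meromorphic frames it has the matrix
\begin{equation}
\label{eqn:H}
\wt M\cdot\bigl(h_{li}\,e^{q_l-\overline{q_i}}\bigr)_{l,i}\cdot\overline{M}^{-1}.
\end{equation}
We say $(\delta,\wt\delta)$ is a \emph{conjugate pair} if there is an $H$ which is moderate on each end. By~\eqref{eqn:H}, this means that $h_{li}=0$ whenever $e^{q_l-q_i}$ is not moderate on the sector. In other words, $H$ respects the Stokes filtrations.

\begin{proposition}
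\label{prop:analytic}
There is a constant~$K$, depending only on the two families, such that every moderate $H$ is $O(e^{Kt})$. The closure of the set of conjugate pairs is a complex analytic subset of $B\times\overline{B}$, where $\overline{B}$ has the conjugate complex structure.
\end{proposition}

\begin{proof}
If the middle factor in~\eqref{eqn:H} is moderate, then it is bounded on narrower sectors. This gives the first statement.

For the second, represent a nonzero antilinear map between the fibers at a basepoint by the complex conjugate of its matrix. The conditions that it commute with the monodromy and that the entries $h_{li}$ above vanish are linear equations in this matrix. By Proposition~\ref{prop:adapted}, they can locally be written with coefficients holomorphic on $B\times\overline B$. They therefore define a closed analytic subset of $B\times\overline{B}\times\mathbb{P}^{n^2-1}$. Discard the irreducible components on which the determinant vanishes identically. By Remmert's proper mapping theorem, what remains has closed analytic image in $B\times\overline{B}$, and the conjugate pairs form a dense subset of this image.
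\end{proof}

\section{Spectral curves}
\label{sec:spectral}

In this section, we attach limiting spectral curves to a sequence of operators. We fix the polar parts and a sequence $R=R_k\to\infty$. To avoid passing repeatedly to subsequences, we take all limits along a nonprincipal ultrafilter, and ``for large~$k$'' refers to this ultrafilter. Thus a locally bounded sequence of holomorphic or uniformly Lipschitz functions converges locally uniformly.

\subsection{Windows}

Fix a countable cover of~$X^\circ$ by relatively compact coordinate disks, using the coordinate~$w$ on those that meet an end. We call these disks \emph{interior windows} and always denote their coordinate by~$w$. An \emph{end window} consists of a pole $p$ and a sequence $t_k\to\infty$. Its domain is~$\C$, and we view a sequence of functions $f_k$ on the end as the sequence $f_k(w+t_k)$ on this domain.

Let $\ell$ be a common denominator for all exponents in the polar parts. Let $\mathcal{S}$ be the finite set of positive $r\in\frac1\ell\mathbb{Z}$ not exceeding their largest degree. An end window has a \emph{position}
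\[
\lim\,(t_k-r^{-1}\log R_k)\in[-\infty,\infty]
\]
for each $r\in\mathcal{S}$. We call the window a \emph{neck} if all of its positions are infinite. Two end windows at the same pole are \emph{similar} if they are necks with the same positions, or if both have finite position for the same~$r$. In the second case they differ by a convergent translation, and we use its limit to identify their domains. There are finitely many similarity classes.

Let $c$ be a linear combination of the polar parts at~$p$. In an end window at~$p$, the sequence $c/R$ tends to zero, to a nonzero multiple of $e^{w\deg c}$, or to infinity, according to the position for $r=\deg c$. This limit is the same in similar windows.

Two polar parts belong to the same \emph{cluster} if their difference is $O(R)$ in the window. We write $n_a$ for the number of indices $i$ with $\lambda_i$ in the cluster~$a$. We fix an ordering of the polar parts and let $c_a$ be the first element of~$a$. In an interior window there is by convention one cluster, with $n_a=n$ and $c_a=0$. In either case, let $D$ be the block diagonal matrix with scalar blocks $c_a$ of sizes~$n_a$.

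\subsection{Admissible sequences}

A \emph{normed local system} is a local system of rank~$n$ on~$X^\circ$ with a Hermitian norm on each stalk. The norm need not be continuous, but it must be locally comparable to a flat one.

\begin{definition}
\label{def:admissible}
A sequence of normed local systems is \emph{admissible} if for each window and each cluster there is a monic polynomial $\chi_a(w,y)$ of degree~$n_a$ in~$y$, with holomorphic coefficients, such that the following hold.
\begin{enumerate}
\item Near each point of each window, the sections $s$ can be identified with the solutions $v$ of a holomorphic system $v'=(D+RN_k)v$, so that $|s|=e^{o(R)}|v|$ uniformly. The matrices $N_k$ converge uniformly, and the $a$th diagonal block of the limit has characteristic polynomial~$\chi_a$.
\item Similar windows have the same polynomials~$\chi_a$.
\end{enumerate}
We call the $\chi_a$ the \emph{spectral polynomials}. The equations $\chi_a=0$ define the limiting spectral curves.
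\end{definition}

\subsection{Sequences of operators}

Let $L_k=L_0+\delta_k$ with $\delta_k\in B$ and $\|\delta_k\|_{R_k}\leq1$. Fix distinct complex numbers $y_1,\dots,y_n$. In a given window, take for the $\gamma_i$ the functions
\begin{equation}
\label{eqn:test}
c_a+Ry_m\qquad(1\leq m\leq n_a).
\end{equation}
Two of these from the same cluster differ by a nonzero constant multiple of~$R$. The difference of two from distinct clusters is asymptotic to a monomial much larger than~$R$. Thus Lemma~\ref{lem:frame} applies.

We define a norm on $\V(L_k)$ as follows. Outside the regions $t\geq2\ell\log R$, we use a fixed norm on $(n-1)$-jets, equal on the ends to the Euclidean norm of $(\partial^{j-1}s)_j$. Inside these regions we use the Euclidean norm of the vector $v$ of Lemma~\ref{lem:frame}, formed with the functions $c+Ry_m$ for $c$ a polar part and $m\leq\deg I_c$. Going around the pole permutes these functions, so the norm is single-valued.

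A sequence of points in these regions defines a window in which distinct polar parts lie in distinct clusters. The asymptotic formulas of Lemma~\ref{lem:frame} therefore hold uniformly throughout the regions. Since $R\leq e^t$ there, our norm is defined for large~$k$ and differs from the norm on jets by a factor $O(e^{Kt})$, with $K$ independent of~$k$.

\begin{proposition}
\label{prop:admissible}
With these norms, the sequence $\V(L_k)$ is admissible.
\end{proposition}

\begin{proof}
We use the system~\eqref{eqn:system} for the functions~\eqref{eqn:test}. At points with $t\geq2\ell\log R$ we have $|s|=|v|$. At the other points, $W\diag(\kappa_i)$ and its inverse are bounded by a power of~$R$, so $|s|=e^{o(R)}|v|$.

If $\gamma_i=c_a+Ry_m$, then
\begin{equation}
\label{eqn:evaluate}
L_k[\gamma_i]=\sum_j(L_k)^{c_a}_j\,R^jy_m^j.
\end{equation}
Moreover $|R\Delta_i|$ is locally comparable to $\Pi_{c_a}$ in an end window and to $R^n$ in an interior window. By Lemma~\ref{lem:norms}, the functions $\kappa_iL_k[\gamma_i]/R$ are locally bounded, and so they have holomorphic limits~$\beta_i$. This proves~(1) of Definition~\ref{def:admissible}. Indexing the cluster~$a$ by~$m$, we find
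\begin{equation}
\label{eqn:chi}
\chi_a(w,y)=\prod_{m=1}^{n_a}(y-y_m)\cdot\Bigl(1+\sum_{m=1}^{n_a}\frac{\beta_m(w)}{y-y_m}\Bigr).
\end{equation}

Condition~(2) is clear for windows that differ by a translation. In a neck, for large~$k$ we have $\Pi_{c_a}=R^{n_a}|z|^{-d}$ on any compact set, and $R\Delta_i$ is asymptotic to a constant multiple of $R^{n_a}z^{-d}$. The number $d$ and the constant depend only on the clusters and on the~$y_m$. The limit of $R^{j-n_a}z^d(L_k)^{c_a}_j$ is a bounded entire function, so it is constant. Averaging over a period in $\Im w$ identifies it with the limit of the constant terms of these Laurent series in $z^{1/\ell}$. This limit does not involve~$t_k$, so similar necks have the same~$\beta_i$.
\end{proof}

The spectral polynomials determine the sequence to leading order in the following sense.

\begin{lemma}
\label{lem:determine}
Let $L_k$ and $\wt L_k$ be two sequences as above, with the same polar parts. Suppose they have the same spectral polynomials in every window, for every ordering of the polar parts and every choice of the~$y_m$. Then $\|L_k-\wt L_k\|_{R_k}\to0$.
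\end{lemma}

\begin{proof}
Choose $p$, $c$, $j$, and points $w_k$ at which the ratio defining the norm attains at least half of its value. We may assume that $p$, $c$,~$j$ are independent of~$k$ and that $\Im w_k$ is bounded. Then $w_k$ converges in some window. Order the polar parts so that $c$ comes first.

By~\eqref{eqn:chi}, the value $\chi_a(w,y_1)$ determines~$\beta_1$. In an end window we conclude that $(L_k-\wt L_k)[c+Ry_1]=o(\Pi_c)$. Applying this to $n$ different values of~$y_1$ and using~\eqref{eqn:evaluate}, we get $(L_k-\wt L_k)^c_jR^j=o(\Pi_c)$. In an interior window, the same argument shows that the coefficient of $\partial^j$ in $L_k-\wt L_k$ is $o(R^{n-j})$ for every~$j$. Since $c$ and its derivatives are locally bounded there, the same holds for $(L_k-\wt L_k)^c$.
\end{proof}

\section{Comparing spectral curves}
\label{sec:comparison}

In this section, we show that isomorphic admissible sequences have the same spectral curves. We assume $|P|\geq2$. Let $\V_k$ and $\wt\V_k$ be admissible sequences, and let $H_k:\V_k\to\wt\V_k$ be linear or antilinear isomorphisms satisfying
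\begin{equation}
\label{eqn:moderate}
\|H_k\|\leq C_ke^{Kt}
\end{equation}
on the ends. The exponent $K$ is independent of~$k$, but nothing is assumed about~$C_k$. For a fixed $1\leq j\leq n$, we consider the functions
\[
u_k=R^{-1}\log\|{\textstyle\bigwedge^j}H_k\|:X^\circ\to\mathbb{R}.
\]

\subsection{Local asymptotics}

We begin with a crude form of the WKB approximation, which allows repeated eigenvalues.

\begin{lemma}
\label{lem:wkb}
Consider an admissible sequence and a window.
\begin{enumerate}
\item Near any point, we can take the matrices $N_k$ in Definition~\ref{def:admissible} to be block diagonal.
\item Near any point outside a discrete set, there are bases $s_1,\dots,s_n$ with
\[
\Bigl|\sum_ix_is_i\Bigr|=e^{o(R)}\max_i|x_ie^{\phi_i}|,\qquad \phi_i'=c_{a(i)}+R\nu_i,
\]
where the $\nu_i$ with $a(i)=a$ are the roots of~$\chi_a$, counted with multiplicity.
\end{enumerate}
\end{lemma}

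\begin{proof}
Part~(1) is the local form of Lemma~\ref{lem:split}. For~(2), we treat each block separately and remove the scalar~$c_a$. Outside a discrete set, the roots $\nu_i$ are locally holomorphic, and any two are identical or everywhere distinct. The limit of the~$N_k$ then preserves a full flag over the field of meromorphic germs. Saturating this flag, we can make the limit upper triangular by a holomorphic change of frame.

Next conjugate by $\diag(\epsilon_k^i)$, where $\epsilon_k\to0$ sufficiently slowly. This changes norms by $e^{o(R)}$ and brings the system to the form $v'=R(\diag(\nu_i)+o(1))v$. A second application of Lemma~\ref{lem:split} separates the distinct~$\nu_i$. In each remaining block, Gronwall's inequality shows that a fundamental matrix is $e^{R\int\nu_i}$ times a matrix which, together with its inverse, has norm~$e^{o(R)}$.
\end{proof}

Let $h$ be the matrix of~$H_k$ in bases as in part~(2). Write $h_{JI}$ for its $j\times j$ minors, and put $\phi_I=\sum_{i\in I}\phi_i$. Then
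\begin{equation}
\label{eqn:max}
u_k=\max_{I,J}R^{-1}\bigl(\log|h_{JI}|+\Re(\wt\phi_J-\phi_I)\bigr)+o(1).
\end{equation}
At a point $w$ of the window, let $\Sigma(w)$ be the set of all finite values of
\[
\lim R^{-1}\sum_am_ac_a+\sum\wt\nu-\sum\nu.
\]
Here the $m_a$ are integers with $|m_a|\leq n$, and the last two sums consist of $j$ roots of the $\wt\chi_a$ and of the~$\chi_a$, respectively. The set $\Sigma(w)$ is finite, and it is the same in similar windows.

\begin{lemma}
\label{lem:subharmonic}
Let $M_k$ be real numbers such that $u_k-M_k$ is bounded above near a point of a window, uniformly in~$k$. Then near this point $u_k-M_k$ converges uniformly, either to~$-\infty$ or to a continuous subharmonic function~$U$. In the second case, $2\,\partial U/\partial w\in\Sigma(w)$ on a dense open set.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:wkb}(1) to both sequences. The matrix of $\bigwedge^jH_k$ breaks into blocks, indexed by the number of factors taken from each cluster in the source and in the target. Up to~$o(1)$, the function $u_k-M_k$ is thus a maximum of finitely many terms
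\[
R^{-1}\Re\int c+f_k,
\]
where $c=\sum m_ac_a$ and the $f_k$ are uniformly Lipschitz. If $c/R$ has a finite limit, the term is uniformly Lipschitz, and it converges to~$-\infty$ or to a continuous function. Otherwise $|c|/R\to\infty$ uniformly. Since the term is bounded above on a disk, the gradient estimate for harmonic functions shows that it tends to~$-\infty$ on smaller disks. This proves the convergence.

Outside a discrete set, the same reasoning applies to the terms of~\eqref{eqn:max}. It shows that $U$ is locally a maximum of finitely many harmonic functions, each of which satisfies the stated condition on the derivative. Finally, a continuous function which is subharmonic outside a discrete set is subharmonic.
\end{proof}

\subsection{A maximum principle}

Lemma~\ref{lem:subharmonic} gives no rate of convergence, and its errors could add up along a neck. We get around this by using a harmonic barrier whose derivative avoids the sets~$\Sigma(w)$.

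\begin{proposition}
\label{prop:constant}
In every window there are constants $M_k$ such that $u_k-M_k\to0$ locally uniformly.
\end{proposition}

\begin{proof}
For an end window $(p,t_k)$, put $T_k=t_k$ and let $Y=\C$ be its domain. To treat all interior windows together, choose any~$p$, and put $T_k=1$ and $Y=X^\circ$.

There is a harmonic function $\psi$ on~$X^\circ$ such that $\psi-(1-|P|)t$ extends harmonically over~$p$ and $\psi-t$ extends harmonically over each other pole. Choose a point $x_k$ on the circle $t=T_k$ in the end at~$p$, and define
\[
G_k=\psi-\psi(x_k)+|P|\max(t-T_k,0),
\]
where the last term is supported on the end at~$p$. Then $G_k$ is harmonic off this circle and grows like~$t$ on every end. The sequence $G_k$ is locally bounded on~$Y$.

Let $\epsilon>0$. By~\eqref{eqn:moderate}, the function $u_k-\epsilon G_k$ is bounded above for large~$k$. Choose a point $\xi_k$ where it comes within $1/k$ of its supremum, so that
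\begin{equation}
\label{eqn:barrier}
u_k-u_k(\xi_k)\leq\epsilon\bigl(G_k-G_k(\xi_k)\bigr)+1/k.
\end{equation}
We claim that, for all but countably many~$\epsilon$, the point $\xi_k$ lies in the end at~$p$ and $t(\xi_k)-T_k\to0$.

Suppose this fails for some~$\epsilon$. The sequence $\xi_k$ converges to a point $\xi$ of some window. Near~$\xi$, the functions $G_k-G_k(\xi_k)$ converge to a nonconstant harmonic function~$G$. Up to a constant, $G$ is $t$ or $(1-|P|)t$ in an end window, and it is $\psi$ or $\psi+|P|t$ in an interior window. By~\eqref{eqn:barrier} and Lemma~\ref{lem:subharmonic}, the functions $u_k-u_k(\xi_k)$ converge near~$\xi$ to a subharmonic function $U\leq\epsilon G$, with equality at~$\xi$. Hence $U=\epsilon G$ near~$\xi$, and therefore
\[
2\epsilon\,\partial G/\partial w\in\Sigma(w)
\]
at some point $w\in\mathbb{Q}+i\mathbb{Q}$ where $\partial G/\partial w\neq0$. Up to similarity there are only countably many windows, and each set $\Sigma(w)$ is finite. This leaves countably many possibilities for~$\epsilon$ and proves the claim.

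Now let $M_k$ be the supremum of~$u_k$ on the annulus $|t-T_k|\leq\frac12$ in the end at~$p$. By the claim and~\eqref{eqn:barrier}, we have
\[
u_k-M_k\leq\epsilon(G_k+C)+1/k
\]
for arbitrarily small~$\epsilon$ and large~$k$, with $C$ independent of both. Thus $u_k-M_k$ is locally bounded above on~$Y$, and its supremum on the annulus is zero. Since $Y$ is connected, Lemma~\ref{lem:subharmonic} shows that it converges on~$Y$ to a continuous subharmonic function~$U$. Letting $\epsilon\to0$ gives $U\leq0$. As $U$ vanishes at a point of the annulus, it vanishes identically.
\end{proof}

\subsection{The comparison theorem}

We can now match the roots of the spectral polynomials one at a time.

\begin{theorem}
\label{thm:comparison}
Under the assumptions of this section, $\chi_a=\wt\chi_a$ for every window and every cluster.
\end{theorem}

\begin{proof}
Choose a point $x$ near which Lemma~\ref{lem:wkb}(2) applies to both sequences, and normalize the bases so that $\phi_i(x)=\wt\phi_i(x)=0$. After reordering the bases, Gaussian elimination with complete pivoting gives
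\[
h=h_-\diag(\alpha_1,\dots,\alpha_n)\,h_+.
\]
Here $h_-$ and $h_+$ are lower and upper unitriangular with entries of modulus at most~$1$, and $|\alpha_{i+1}|\leq2|\alpha_i|$. For every~$j$, the leading $j\times j$ minor of~$h$ is therefore comparable to the largest one. We may assume that the orderings are independent of~$k$.

By~\eqref{eqn:max} and Proposition~\ref{prop:constant}, we have near~$x$
\[
R^{-1}\Re\sum_{i\leq j}(\wt\phi_i-\phi_i)\leq u_k-u_k(x)+o(1)=o(1).
\]
The left hand side is harmonic and vanishes at~$x$, so its gradient tends to zero by Harnack's inequality. This holds for every~$j$, and hence $\wt\phi_i'-\phi_i'=o(R)$ for every~$i$. It follows that the $i$th elements of the two bases belong to the same cluster and that $\wt\nu_i=\nu_i$. Thus $\chi_a=\wt\chi_a$ near~$x$, and therefore on the whole window.
\end{proof}

\section{Real opers}

We now prove the theorems stated in the introduction. We may assume $|P|\geq2$. Indeed, at a point where the operators are holomorphic, they all have the same formal type, every basis is adapted, and every isomorphism is moderate. Adding such a point to~$P$ embeds $\Op(\tau)$ in a larger affine space. It preserves conjugacy, and a Stokes cocycle restricts to one on a refinement of the cover.

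\subsection{Discreteness}

Choose $L_0\in\Op(\tau)$ and $\wt L_0\in\Op(\wt\tau)$, and use them to identify both spaces with~$B$.

\begin{proposition}
\label{prop:estimate}
Let $\epsilon>0$. If $R$ is sufficiently large, then every conjugate pair with $\|\delta\|_R\leq1$ and $\|\wt\delta\|_R\leq1$ satisfies $\|\delta-\wt\delta\|_R\leq\epsilon$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples $(L_k,\wt L_k)$ with $R_k\to\infty$. Their local systems form admissible sequences by Proposition~\ref{prop:admissible}, and the isomorphisms between them satisfy~\eqref{eqn:moderate} by Proposition~\ref{prop:analytic}. Theorem~\ref{thm:comparison} and Lemma~\ref{lem:determine} give $\|L_k-\wt L_k\|_{R_k}\to0$. Since $\|L_0-\wt L_0\|_{R_k}\to0$ by Lemma~\ref{lem:norms}, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:real} and~\ref{thm:pairs}]
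Let $V\subset B\times\overline{B}$ be the closure of the set of conjugate pairs, which is analytic by Proposition~\ref{prop:analytic}. Suppose it has an irreducible component $V_1$ of positive dimension, and fix a point $v\in V_1$.

By John's theorem, there are Hermitian norms with $\|\delta\|_R\leq|\delta|_R\leq(\dim B)^{1/2}\|\delta\|_R$. Put $S=|\delta|_R^2+|\wt\delta|_R^2$. By Lemma~\ref{lem:norms} and Proposition~\ref{prop:estimate}, we can take $R$ so large that $S(v)<\frac18$ and $|\delta-\wt\delta|_R^2\leq\frac18$ on $V\cap\{S<1\}$. The function
\[
F=S-|\delta-\wt\delta|_R^2=2\Re\langle\delta,\wt\delta\rangle_R
\]
is pluriharmonic on $B\times\overline{B}$. It satisfies $F(v)<\frac18$, while $F\geq\frac38$ on $V_1\cap\{S=\frac12\}$. Hence $F|_{V_1}$ has a local minimum and is constant. But $V_1$ is connected and noncompact, so it meets $\{S=\frac12\}$, a contradiction.

Thus $V$ is discrete, which proves Theorem~\ref{thm:pairs}. Taking $\wt\tau=\tau$ and restricting to the diagonal gives Theorem~\ref{thm:real}.
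\end{proof}

\subsection{Growth of the Stokes data}

To estimate a Stokes cocycle from below, we compare the norms of Section~\ref{sec:spectral} with norms built from the cocycle itself.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
If the theorem fails, there are operators $L_k=L_0+\delta_k$ and Stokes cocycles $g_k$ with $|\delta_k|\to\infty$ and $\log\|g_k\|=o(|\delta_k|^{1/n})$. By Lemma~\ref{lem:norms}, we can choose $R_k$ with $\|\delta_k\|_{R_k}=1$, and then $|\delta_k|=O(R_k^n)$. Thus $R_k\to\infty$ and $\log\|g_k\|=o(R_k)$.

Replace the sectors by narrower ones so that we still have a cover. On each set of the cover, use the chosen basis to define
\[
\Bigl|\sum_ix_is_i\Bigr|^2=\sum_i|x_ie^{q_i}|^2,
\]
where we take $q_i=0$ on the disks. On an overlap of two sectors, a nonzero entry of the transition matrix is accompanied by a bounded exponential. The norms on any overlap therefore agree up to a factor $O(\|g_k\|)=e^{o(R)}$. Choosing one of them at each point, we obtain an admissible sequence, with the system $v'=\diag(\lambda_i)v$ in end windows and $v'=0$ in interior windows. Its spectral polynomials depend only on the polar parts.

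By the remark after Proposition~\ref{prop:adapted}, the identity map from the sequence of Proposition~\ref{prop:admissible} to this one satisfies~\eqref{eqn:moderate}. By Theorem~\ref{thm:comparison}, the spectral polynomials of the sequence $L_k$ thus depend only on the polar parts. The same argument applies to the constant sequence~$L_0$, with a fixed Stokes cocycle on any sufficiently fine cover. Lemma~\ref{lem:determine} now gives $\|\delta_k\|_{R_k}\to0$, a contradiction.
\end{proof}

\subsection{Other groups}
\label{sec:groups}

Let $G$ be a simple adjoint group with Lie algebra~$\mathfrak{g}$. Let $f$ be the lowering element of a principal $\mathfrak{sl}_2$, with grading element $\rho$ normalized by $[\rho,f]=-f$. Choose a basis $p_j$ for the centralizer of the raising element with $[\rho,p_j]=(d_j-1)p_j$. By~\cite{BD}, the $G$-opers on~$X^\circ$ are connections on a fixed bundle, each has a unique form
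\[
\partial+f+\sum_ju_jp_j
\]
in a local coordinate, and they form an affine space over $\bigoplus_jH^0(X^\circ,\omega^{\otimes d_j})$.

Fix an oper $\nabla_0$ whose coefficients in the coordinate~$w$ are meromorphic in~$z$. Assume that at each pole there is a rational $r\geq0$ such that the functions $z^{rd_j}u_j$ have finite limits~$u_j^\infty$. If $r>0$, assume also that $f+\sum u_j^\infty p_j$ is regular semisimple. The space of accessory parameters is
\[
B=\bigl\{(\delta_j):z^{r(d_j-1)}\delta_j\to0\text{ at each pole}\bigr\}.
\]
Two opers are \emph{conjugate} if one flat bundle is isomorphic to the complex conjugate of the other, with respect to the split real form, by an isomorphism which is moderate in the adjoint representation. The isomorphism is then moderate in every representation.

\begin{theorem}
The conjugate pairs form a closed discrete subset of $(\nabla_0+B)^2$. In particular, the real opers in $\nabla_0+B$ form a closed discrete set.
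\end{theorem}

\begin{proof}
As before, we may assume $|P|\geq2$. We use the norms
\[
\|\delta\|_R=\max_{p,j}\ \sup_{t\geq0}\frac{|\delta_j|}{R\,\max(R,e^{rt})^{d_j-1}},
\]
which tend to zero for fixed~$\delta$. By the maximum principle, the supremum is attained at a point with $e^{rt}\leq R$.

Fix a nontrivial representation of~$G$. The change of frame $\varphi^\rho$, for a nonvanishing function~$\varphi$, replaces the connection matrix by
\begin{equation}
\label{eqn:shear}
\varphi\Bigl(f+\sum_j\varphi^{-d_j}u_jp_j\Bigr)+(\varphi'/\varphi)\rho.
\end{equation}
Take first $\varphi=e^{rw}$. If $r>0$, the leading term is regular semisimple. Diagonalizing term by term, we find a further change of frame, holomorphic and invertible at the origin in a root of~$z$, which brings $\nabla_0$ to the form~\eqref{eqn:prepared}. The parameter $\delta$ enters only through the functions $z^{r(d_j-1)}\delta_j$, so the family is prepared. For $r=0$ this is immediate. The proof of Proposition~\ref{prop:analytic} applies with the projective space replaced by the closure of~$G$ in $\mathbb{P}(\operatorname{End}\mathfrak{g})$, and with the determinant locus replaced by the boundary of~$G$.

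It remains to prove Proposition~\ref{prop:estimate} in this setting. Consider a sequence with $\|\delta\|_R\leq1$. Give the flat sections $v$ the norm $|\max(R,e^{rt})^{-\rho}v|$ on the ends and a fixed norm elsewhere. We check that this sequence is admissible.

In an end window with $e^{rt_k}/R\to\infty$, we use the prepared frame. By the Schwarz lemma, $z^{r(d_j-1)}\delta_j=o(R)$ there, so the spectral polynomials depend only on the polar parts. In any other window there is one cluster, and we use~\eqref{eqn:shear} with $\varphi=R$. The functions $R^{-d_j}u_j$ are locally bounded and have limits~$\hat u_j$. In a neck, $\hat u_j$ is the limit of the constant terms of the Laurent series, as in Proposition~\ref{prop:admissible}. This proves admissibility.

Now take a sequence of conjugate pairs, and consider a window of the second kind. By Theorem~\ref{thm:comparison}, the two limits $f+\sum\hat u_jp_j$ have the same characteristic polynomial in every representation of~$G$. Their semisimple parts are therefore conjugate. Both lie in Kostant's section of the adjoint quotient, so they are equal. The points at which $\|\delta-\wt\delta\|_R$ is attained converge in such a window, and hence $\|\delta-\wt\delta\|_R\to0$. The proof is completed exactly as for Theorem~\ref{thm:pairs}.
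\end{proof}

It would be interesting to remove the assumption on the leading terms from this theorem. Theorem~\ref{thm:comparison} already allows arbitrary polar parts, so what is missing is an analog, for a general group, of the norms and frames of Section~\ref{sec:operators}.

\end{document}
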